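\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathsf{R}}
\newcommand{\Rcc}{\mathsf{R}^{\mathsf{cc}}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\disc}{\mathsf{disc}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}

\title{A Lifting Theorem for Randomized Communication\\ with Gadgets Independent of the Input Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $\R_\epsilon(\cdot)$ and $\Rcc_\epsilon(\cdot)$ for randomized query and communication complexity with error $\epsilon$. Let $f\subseteq\{0,1\}^n\times\mathcal R$ be any relation, and let $g$ be any two-party Boolean function of discrepancy $2^{-\Delta}$ under a product distribution, where $\Delta$ exceeds an absolute constant. We prove that $\Rcc_{1/3}(f\circ g^n)=\Omega(\min\{\Delta\cdot\R_{4/9}(f),\,2^{\Omega(\Delta)}\})$. Earlier lifting theorems for randomized query complexity require $\Delta=\Omega(\log n)$, whereas this bound does not involve $n$. In particular, inner product on $O(\log \R_{4/9}(f))$ bits lifts $f$ with the optimal factor, and inner product on $\omega(\log\log n)$ bits lifts every super-polylogarithmic lower bound to a super-polylogarithmic one.
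\end{abstract}

\section{Introduction}

Let $f\subseteq\{0,1\}^n\times\mathcal R$ be a relation and let $g:\X\times\Y\to\{0,1\}$ be a function, called the \emph{gadget}. In the communication problem $f\circ g^n$, Alice holds $x\in\X^n$ and Bob holds $y\in\Y^n$. They must solve $f$ on the string $z=(g(x_1,y_1),\ldots,g(x_n,y_n))$. One way to do so is to run a query algorithm for $f$ and evaluate a copy of $g$ for each query. A \emph{lifting theorem} says that no protocol is much better than this.

For randomized computation, lifting is known when the gadget becomes harder as $n$ grows. Let $2^{-\Delta(g)}$ be the least discrepancy of $g$ under a product distribution. The theorems of \cite{GPW17,CFKMP,MM22} all need $\Delta(g)=\Omega(\log n)$, however small the query complexity of $f$ is. Removing this dependence on $n$ is a well-known problem; see \cite{CFKMP,BK22,GSTW23}. For deterministic protocols and the index gadget, \emph{graduated} lifting theorems replace $n$ by the complexity of $f$ \cite{GKMP20,LMMPZ22}. We prove a graduated theorem for randomized protocols, and it holds for every gadget of low discrepancy.

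\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that, for every $n$, every relation $f\subseteq\{0,1\}^n\times\mathcal R$ and every gadget $g$ with $\Delta=\Delta(g)\ge C$,
\[
\Rcc_{1/3}(f\circ g^n)\ \ge\ \frac1C\cdot\min\left\{\Delta\cdot\R_{4/9}(f),\ 2^{\Delta/C}\right\}.
\]
\end{theorem}

Section~\ref{sec:prelim} defines these measures. By Theorem~\ref{thm:main}, the full lower bound $\Omega(\Delta\cdot\R_{4/9}(f))$ holds as soon as $\Delta\ge 2C\log(\R_{4/9}(f)+2)$. Since $\R_{4/9}(f)\le n$, this includes the range $\Delta=\Omega(\log n)$ of the earlier theorems, up to the value of the constant.

If $f$ is a Boolean function, partial or total, the error $4/9$ can be replaced by $1/3$. Inner product on $b$ bits has $\Delta(\IP_b)\ge b/2$, and so
\[
\Rcc_{1/3}(f\circ\IP_b^n)=\Theta(b\cdot\R_{1/3}(f))\qquad\text{whenever } b\ge 4C\log(\R_{1/3}(f)+2).
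\]
For example, a lower bound of $\log^k n$ queries lifts with a gadget on $O(k\log\log n)$ bits, whose alphabet has polylogarithmic size. If $b=\omega(\log\log n)$ and $b$ is at most polylogarithmic, then $f\circ\IP_b^n$ has a polylogarithmic protocol exactly when $f$ has a polylogarithmic query algorithm. The index gadget on $m$ bits has $\Delta\ge\frac12\log m$, so an index gadget of size polynomial in $\R_{4/9}(f)$ also suffices.

A gadget that is too weak for Theorem~\ref{thm:main} can be amplified. Let $g_t^\oplus$ denote the XOR of $t$ independent copies of $g$. Section~\ref{sec:xor} proves the following.

\begin{theorem}\label{thm:xor}
There is an absolute constant $C'$ such that, for every relation $f$, every gadget $g$ with $\Delta(g)\ge3$ and every $t\ge C'\log(\R_{4/9}(f)+2)$,
\[
\Rcc_{1/3}\left(f\circ (g_t^\oplus)^n\right)=\Omega\left(t\cdot\Delta(g)\cdot\R_{4/9}(f)\right).
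\]
\end{theorem}

We do not obtain one gadget of constant size that works for every $f$. When $\R_{4/9}(f)=n^{\Omega(1)}$, the full lower bound in Theorem~\ref{thm:main} again needs $\Delta=\Omega(\log n)$.

Lifting goes back to Raz and McKenzie \cite{RM99}. G\"o\"os, Pitassi and Watson \cite{GPW17} proved the first randomized version, for an index gadget of size polynomial in $n$. Chattopadhyay, Filmus, Koroth, Meir and Pitassi \cite{CFKMP} handled $b$-bit gadgets with $\Delta=\Omega(b)$ and $b=\Omega(\log n)$. The closest result to ours is that of Manor and Meir \cite{MM22}, who need only $\Delta=\Omega(\log n)$.

Smaller gadgets are known to lift measures that lie below randomized query complexity. Examples are approximate degree \cite{She11}, critical block sensitivity \cite{GP18} and the classical adversary bound \cite{ABK21}. For total functions these results give a polynomial relation between query and communication complexity. They do not give the tight bound, and for partial functions they do not give a polynomial relation.

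\subsection{Our techniques}\label{sec:techniques}

Our argument resembles the proof by Anshu et al.\ \cite{AGJ+17} of a composition theorem for randomized query complexity. They simulate an algorithm for $f\circ g^n$ using a distribution that ignores $z$, and they query $z_i$ only when the $i$-th block has been examined too closely. If $g$ is hard even for inverse-polynomial bias, the simulation reaches a typical leaf with almost the right probability, in the multiplicative sense. They pay for a small error in each of the $n$ blocks, and so their bias is $1/n^4$.

We give a similar simulation for protocols, where low discrepancy plays the role of hardness at small bias. The simulation treats the inputs of Alice and Bob as independent. When a message makes some blocks too predictable, the speaker's values on these blocks are fixed and the corresponding bits of $z$ are queried. For this step we use blockwise density \cite{GLMWZ16} and the density-restoring partition of \cite{GPW17}, together with its entropy potential.

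The difficulty is to control the error without summing over blocks or sets of blocks. Earlier proofs take such a sum twice: to show that dense inputs hide $z$, and to show that the listener's input stays dense after a query. We replace both sums by a single quadratic quantity $V_\theta$, the discounted Efron--Stein weight of a distribution. It has three properties.
\begin{itemize}
\item A blockwise dense distribution of small entropy deficiency has small $V_\theta$ (Claim~\ref{cl:level}).
\item A distribution with small $V_\theta$ is blockwise dense at most of its points (Claim~\ref{cl:converse}).
\item The listener's $V_\theta$ stays small after a query, for \emph{all} small sets of blocks that the speaker might fix (Claim~\ref{cl:listener}).
\end{itemize}
The first property is a level-$d$ inequality of the kind proved for global functions by Keevash, Lifshitz, Long and Minzer \cite{KLLM} and by Keller, Lifshitz and Marcus \cite{KLM}. Such inequalities were combined with density arguments for a specific streaming problem by Fei, Minzer and Wang \cite{FMW25}. We include a short proof of the version that we need. The third property is the main new step. It replaces the analysis of ``dangerous values'' in \cite{CFKMP,MM22}.

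One more point needs care. If $z_i$ affects the marginal distribution of $x_i$ even slightly, Alice can accumulate this effect over the $n$ blocks without communicating. We therefore first make the marginals exactly independent of $z_i$ (Proposition~\ref{pr:pair}).

\section{Preliminaries}\label{sec:prelim}

All sets are finite. We write $\log$ for the binary logarithm and $\ln$ for the natural one.

\begin{definition}[Randomized complexity]
$\R_\epsilon(f)$ is the least worst-case number of queries of a randomized decision tree that, on every $z$, outputs $o$ with $(z,o)\in f$ with probability at least $1-\epsilon$. $\Rcc_\epsilon(f\circ g^n)$ is the least worst-case length of a public-coin protocol that, on every $(x,y)$, outputs $o$ with $(g^n(x,y),o)\in f$ with probability at least $1-\epsilon$. The output of a protocol is determined by its transcript and the public coins.
\end{definition}

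\begin{definition}[Discrepancy]
For distributions $\alpha$ on $\X$ and $\beta$ on $\Y$, let
\[
\disc_{\alpha,\beta}(g)=\max_{A\subseteq\X,\,B\subseteq\Y}\Big|\E_{x\sim\alpha,\,y\sim\beta}\big[(-1)^{g(x,y)}1_A(x)1_B(y)\big]\Big|.
\]
Define $\Delta(g)$ by $2^{-\Delta(g)}=\min_{\alpha,\beta}\disc_{\alpha,\beta}(g)$.
\end{definition}

Once $\alpha$ and $\beta$ are fixed, expectations and norms refer to them and to their powers, unless stated otherwise. For $h:\X\times\Y\to\mathbb R$, let $\|h\|_{\mathrm{op}}$ be the maximum of $\E[u(x)h(x,y)v(y)]$ over $\|u\|_2,\|v\|_2\le1$. This norm is multiplicative under tensor products. The next fact is standard.

\begin{fact}\label{fa:spectral}
The matrix $G=(-1)^g$ satisfies $\disc_{\alpha,\beta}(g)\le\|G\|_{\mathrm{op}}\le(4\,\disc_{\alpha,\beta}(g))^{1/4}$.
\end{fact}

\begin{proof}
The first inequality is immediate. The sum of the fourth powers of the singular values of $G$ is $\E[G(x,y)G(x,y')G(x',y)G(x',y')]$. For fixed $x',y'$ this has the form $\E[u(x)G(x,y)v(y)]$ with $\pm1$-valued $u$ and $v$, which is a signed sum over four rectangles.
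\end{proof}

\begin{definition}[Hiding pair]
Let $\mu_0,\mu_1$ be distributions on $\X\times\Y$ that have the same marginals $\alpha$ and $\beta$. Restrict $\X$ and $\Y$ to the supports of $\alpha$ and $\beta$, and write
\[
\mu_s(x,y)=\alpha(x)\beta(y)\,(1+h_s(x,y)),\qquad s\in\{0,1\}.
\]
Then $h_s$ has mean zero in each of its two arguments. The pair is \emph{$\lambda$-hiding} if $\|h_s\|_{\mathrm{op}}\le\lambda$ for both values of $s$.
\end{definition}

\begin{proposition}\label{pr:pair}
If $\Delta(g)$ exceeds an absolute constant, then there is a $\lambda$-hiding pair with $\lambda=O(2^{-\Delta(g)/8})$ such that each $\mu_s$ is supported on $g^{-1}(s)$.
\end{proposition}

\begin{proof}
Take $\alpha,\beta$ attaining $\Delta(g)$, and put $\eta=(4\cdot2^{-\Delta(g)})^{1/8}$. By Fact~\ref{fa:spectral}, $\|G\|_{\mathrm{op}}\le\eta^2$. Hence the function $x\mapsto\E_yG(x,y)$ has $2$-norm at most $\eta^2$, and the rows whose mean exceeds $\eta$ in absolute value have total mass at most $\eta^2$. The same holds for columns. Delete all such rows and columns, and condition $\alpha$ and $\beta$ on what remains. For $\eta\le1/2$, every row and column mean is now at most $(\eta+\eta^2)/(1-\eta^2)\le2\eta$ in absolute value, and $\|G\|_{\mathrm{op}}\le\eta^2/(1-\eta^2)\le\eta$.

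Let $H=G-\E_xG-\E_yG+\E G$. Its rows and columns have mean zero. It is obtained from $G$ by orthogonal projections on both sides, so $\|H\|_{\mathrm{op}}\le\eta$. Entrywise we have $|H-G|\le6\eta<1$, so $H$ has the same signs as $G$. Put $p(x)=\E_y|H|$, $q(y)=\E_x|H|$ and $w=\E|H|$. These quantities, and the entries of $|H|$, are all $1\pm6\eta$. Define
\[
\mu_s=\alpha\beta\cdot\frac{|H|+(-1)^sH}{w}.
\]
This is a probability distribution supported on $g^{-1}(s)$. Its marginals $\alpha'=\alpha p/w$ and $\beta'=\beta q/w$ do not depend on $s$. Relative to these marginals,
\[
h_s=\Big(\frac{w|H|}{pq}-1\Big)+(-1)^s\,\frac{wH}{pq}.
\]
The first term is $O(\eta)$ entrywise, and therefore also in operator norm. For the second term,
\[
\E_{\alpha',\beta'}\Big[u\,\frac{wH}{pq}\,v\Big]=\frac1w\E_{\alpha,\beta}[uHv]=O(\eta)\,\|u\|_{L^2(\alpha')}\|v\|_{L^2(\beta')}.\qedhere
\]
\end{proof}

From now on $\alpha$ and $\beta$ are the marginals of a $\lambda$-hiding pair. For $z\in\{0,1\}^n$ and $S\subseteq[n]$, put
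\[
\mu^z=\mu_{z_1}\times\cdots\times\mu_{z_n},\qquad
h_S=\prod_{i\in S}h_{z_i}(x_i,y_i),\qquad
M_S=\prod_{i\in S}\big(1+h_{z_i}(x_i,y_i)\big).
\]
The string $z$ in $h_S$ and $M_S$ will be fixed by the context. Note that $\|h_S\|_{\mathrm{op}}\le\lambda^{|S|}$ and $M_S=\sum_{T\subseteq S}h_T$.

The following notions are stated for $\X$, and are used for $\Y$ as well. For $J\subseteq[n]$, $u:\X^J\to\mathbb R$ and $S\subseteq J$, let $u_S=\E[u\mid x_S]$. The \emph{Efron--Stein components} of $u$ are
\[
u^{=S}=\sum_{T\subseteq S}(-1)^{|S\setminus T|}u_T.
\]
They are mutually orthogonal, and $u_S=\sum_{T\subseteq S}u^{=T}$. The function $u^{=S}$ depends only on $x_S$ and has mean zero in each coordinate of $S$.

\begin{definition}[Density, weight]
A \emph{density} is a function $a\ge0$ on $\X^J$ with $\E a=1$. We write $x\sim a$ for a sample from the distribution $a\cdot\alpha^J$. A density is \emph{$r$-dense} if $a_S\le r^{|S|}$ pointwise for every $S\subseteq J$. The \emph{weight} of a function $u$ at rate $\theta$ is
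\[
V_\theta(u)=\sum_{\emptyset\ne S\subseteq J}\theta^{|S|}\,\|u^{=S}\|_2^2.
\]
\end{definition}

Densities of small weight hide the bits of $z$.

\begin{proposition}\label{pr:mix}
For densities $a$ on $\X^J$ and $b$ on $\Y^J$, and for every $z$,
\[
\big|\E[a(x)b(y)M_J(x,y)]-1\big|\le\sqrt{V_\lambda(a)V_\lambda(b)}.
\]
\end{proposition}

\begin{proof}
Each $h_s$ has mean zero in both arguments, so $\E[ab\,h_S]=\E[a^{=S}b^{=S}h_S]$. This equals $1$ for $S=\emptyset$, and it is at most $\lambda^{|S|}\|a^{=S}\|_2\|b^{=S}\|_2$ in absolute value otherwise. Sum over $S$ and apply Cauchy--Schwarz.
\end{proof}

We use one external inequality.

\begin{fact}\label{fa:moment}
If $\varphi=\sum_{|S|=d}\varphi^{=S}$ and $q\ge2$, then
\[
\|\varphi\|_q\le\big(2\sqrt{q-1}\big)^d\,\Big\|\Big(\sum_S(\varphi^{=S})^2\Big)^{1/2}\Big\|_q.
\]
\end{fact}

This combines two standard results \cite[Sections 9.5 and 10.4]{OD14}. Bourgain's randomization inequality gives $\|\varphi\|_q\le2^d\|\sum_S(\prod_{i\in S}\varepsilon_i)\,\varphi^{=S}(x)\|_q$, where the $\varepsilon_i$ are independent uniform signs. For each fixed $x$, Bonami's inequality bounds the $q$-norm of this degree-$d$ polynomial in $\varepsilon$ by $(q-1)^{d/2}$ times its $2$-norm.

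We now prove the three properties listed in Section~\ref{sec:techniques}. None of the bounds depends on $|J|$, $|\X|$ or $|\Y|$.

\begin{claim}\label{cl:level}
Let $r\ge1$ be an integer and let $B=48r^4$. If $a$ is an $r$-dense density with $\|a\|_\infty\le e^r$, then $\sum_{|S|=d}\|a^{=S}\|_2^2\le B^d$ for every $d$. Consequently, $V_\theta(a)\le2\theta B$ whenever $\theta B\le1/2$.
\end{claim}

\begin{proof}
Call a function $u$ on some $\X^J$ \emph{admissible} if $0\le u\le e^r$ and $u_S\le r^{|S|}$ for all $S$. In particular, $\E u\le1$. We show by induction on $d$ that every admissible $u$ satisfies
\[
W:=\sum_{|S|=d}\|u^{=S}\|_2^2\le B^d.
\]
This is clear for $d=0$. For $d>r$ it follows from $W\le\E u^2\le e^r$. So let $1\le d\le r$.

Fix a set $T$ of size $j$, where $1\le j\le d$, and fix a value $x_T$. For $T'\subseteq T$, let $v^{T'}$ be the function on $\X^{J\setminus T}$ obtained from $u$ by fixing the coordinates in $T'$ to $x_{T'}$ and averaging over those in $T\setminus T'$. Then $r^{-|T'|}v^{T'}$ is admissible. For $S\supseteq T$ we have
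\[
u^{=S}(x_T,\cdot)=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}\,(v^{T'})^{=S\setminus T}.
\]
The triangle inequality and the induction hypothesis give
\begin{equation}\label{eq:cond}
\sum_{S\supseteq T,\ |S|=d}\E\big[(u^{=S})^2\mid x_T\big]\le(1+r)^{2j}B^{d-j}\le(4r^2)^jB^{d-j}.
\end{equation}

Let $\Gamma=\sum_{|S|=d}(u^{=S})^2$, and let $U$ be any set of at most $r^2$ coordinates. Group the sets $S$ according to $T=S\cap U$. The group $T=\emptyset$ contributes at most $W$ to $\E[\Gamma\mid x_U]$, and there are at most $r^{2j}$ groups with $|T|=j$. By \eqref{eq:cond},
\[
\E[\Gamma\mid x_U]\le W+\sum_{j=1}^d(4r^4)^jB^{d-j}\le W+B^d.
\]
For $1\le k\le r$, the function $\Gamma^{k-1}$ is a sum of nonnegative terms, each depending on at most $(k-1)d\le r^2$ coordinates. Therefore $\E\Gamma^k\le(W+B^d)\E\Gamma^{k-1}$, and so $\|\Gamma\|_r\le W+B^d$.

Put $\varphi=\sum_{|S|=d}u^{=S}$. Since $\E u\le1$ and $0\le u\le e^r$, we have $\|u\|_{2r/(2r-1)}\le\sqrt e$. H\"older's inequality and Fact~\ref{fa:moment} with $q=2r$ yield
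\[
W=\E[u\varphi]\le\sqrt e\,\|\varphi\|_{2r}\le\sqrt e\,(8r)^{d/2}\,(W+B^d)^{1/2}.
\]
If $W>B^d$, this gives $W\le2e(8r)^d\le(48r)^d\le B^d$, a contradiction. The bound on $V_\theta(a)$ follows by summing a geometric series.
\end{proof}

\begin{claim}\label{cl:converse}
Let $a$ be a density and let $0<\theta\le1$. With probability at least $1-V_\theta(a)$ over $x\sim a$,
\begin{equation}\label{eq:typical}
a_S(x_S)\le(4/\theta)^{|S|}\qquad\text{for all }S\subseteq J.
\end{equation}
\end{claim}

\begin{proof}
Put $\kappa=3/\theta$. Call a nonempty set $T$ \emph{large at $x$} if $|a^{=T}(x)|>\kappa^{|T|}$. If no set is large at $x$, then $a_S(x_S)\le(1+\kappa)^{|S|}$ for every $S$, and \eqref{eq:typical} holds.

Let $F_T$ be the event that $T$ is large and none of its proper subsets is. This event depends only on $x_T$. On $F_T$,
\[
a_T\le|a^{=T}|+(1+\kappa)^{|T|}\le3^{|T|}\,|a^{=T}|\le(3/\kappa)^{|T|}\,(a^{=T})^2.
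\]
Hence $\Pr_{x\sim a}[F_T]=\E[a_T1_{F_T}]\le\theta^{|T|}\|a^{=T}\|_2^2$. Summing over nonempty $T$ proves the claim.
\end{proof}

Suppose now that Alice's values $x_I$ are fixed and that $z_I$ is queried. Bob's density $b$ on $\Y^J$ is then replaced by a normalization of the following function on $\Y^{J\setminus I}$:
\[
b^{I,x}=\E_{y_I}\big[b(y)\,M_I(x,y)\big].
\]
The last claim says that, for most $x$, this does little harm whichever small set $I$ is chosen.

\begin{claim}\label{cl:listener}
Let $r\ge1$, $0<\theta\le1$ and $\eta>0$, and assume that $4r\lambda^2\le\theta^2$. Fix $z$, and let $a$ and $b$ be densities on $\X^J$ and $\Y^J$. With probability at least $1-V_\theta(a)-V_{2\theta}(b)/\eta$ over $x\sim a$,
\[
\big(\E b^{I,x}-1\big)^2+V_\theta(b^{I,x})\le3\eta\qquad\text{for all }I\subseteq J\text{ with }|I|\le r.
\]
\end{claim}

\begin{proof}
For disjoint $S,L\subseteq J$, define
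\[
b_{S,L}(x_S,y_L)=\E_{y_S}\big[h_S(x,y)\,b^{=S\cup L}(y)\big],\qquad
\psi_{S,L}(x_S)=\E_{y_L}\big[b_{S,L}(x_S,y_L)^2\big].
\]
Applying the bound $\|h_S\|_{\mathrm{op}}\le\lambda^{|S|}$ for each fixed $y_L$ gives
\begin{equation}\label{eq:psi}
\E\psi_{S,L}\le\lambda^{2|S|}\,\|b^{=S\cup L}\|_2^2.
\end{equation}
Let
\[
\Psi(x)=\sum_{S,L}r^{|S|}\theta^{|L|}\,\psi_{S,L}(x_S),
\]
where the sum is over disjoint $S,L\subseteq J$ that are not both empty. The function $\Psi$ does not depend on $I$.

Fix $I$ with $|I|\le r$. For $S\subseteq I$, the expectation $\E_{y_I}[h_S\,b^{=T}]$ vanishes unless $T\cap I=S$. Also, $b_{S,L}$ has mean zero in each coordinate of $y_L$. Therefore
\[
(b^{I,x})^{=L}=\sum_{S\subseteq I}b_{S,L}(x_S,\cdot)\qquad\text{for all }L\subseteq J\setminus I,
\]
where $b_{\emptyset,\emptyset}=1$. Since $\sum_{S\subseteq I}r^{-|S|}=(1+1/r)^{|I|}\le3$, Cauchy--Schwarz gives
\begin{equation}\label{eq:allI}
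\big(\E b^{I,x}-1\big)^2+V_\theta(b^{I,x})\le3\Psi(x).
\end{equation}

It remains to bound $\Psi$. Let $F$ be the set of $x$ that satisfy \eqref{eq:typical}. As $\psi_{S,L}$ is nonnegative and depends only on $x_S$, we have
\[
\E_{x\sim a}[1_F\,\psi_{S,L}]\le(4/\theta)^{|S|}\,\E\psi_{S,L}.
\]
Combining this with \eqref{eq:psi} and $4r\lambda^2/\theta\le\theta$, we get
\[
\E_{x\sim a}[1_F\,\Psi]\le\sum_{S,L}\theta^{|S|+|L|}\,\|b^{=S\cup L}\|_2^2=V_{2\theta}(b).
\]
The equality holds because a set $T$ can be split into $(S,L)$ in $2^{|T|}$ ways. By Claim~\ref{cl:converse} and Markov's inequality, $\Pr_{x\sim a}[\Psi(x)>\eta]\le V_\theta(a)+V_{2\theta}(b)/\eta$. The claim now follows from \eqref{eq:allI}.
\end{proof}

Finally, we recall the density-restoring partition of \cite{GPW17}. Let $a$ be a density on $\X^J$ and let $r>1$. Repeat the following while the remaining subset of $\X^J$ has positive mass $p$ under $a$.
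\begin{enumerate}
\item Let $\tilde a$ be $a$ conditioned on the remaining subset.
\item Choose a largest $I\subseteq J$ for which some value $\xi$ has $\tilde a_I(\xi)\ge r^{|I|}$. The empty set always qualifies.
\item Remove the remaining points with $x_I=\xi$. They form one part, with \emph{label} $(I,\xi,p)$.
\end{enumerate}

\begin{fact}[\cite{GPW17}]\label{fa:partition}
Let $a'$ be the density on $\X^{J\setminus I}$ obtained by conditioning $a$ on a part with label $(I,\xi,p)$. Then $a'$ is $r$-dense and $\|a'\|_\infty\le\|a\|_\infty/(p\,r^{|I|})$. Moreover, the label of the part containing $x\sim a$ satisfies $\E[p^{-1/2}]\le2$.
\end{fact}

\begin{proof}
We have $a'=\tilde a(\xi,\cdot)/\tilde a_I(\xi)$ and $\tilde a\le a/p$, which gives the bound on $\|a'\|_\infty$. If $a'$ were not $r$-dense, then $I$ could have been enlarged. If $1=p_1>p_2>\cdots$ are the successive remaining masses, ending with $0$, then $\sum_k(p_k-p_{k+1})p_k^{-1/2}\le\int_0^1u^{-1/2}\,du=2$.
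\end{proof}

\section{Lifting Theorem}\label{sec:main}

Theorem~\ref{thm:main} follows from a simulation theorem that applies to any hiding pair.

\begin{theorem}\label{thm:sim}
Let $r\ge4$ be an integer, and let $\mu_0,\mu_1$ be a $\lambda$-hiding pair with $\lambda\le r^{-11}$. Let $\Pi$ be a deterministic protocol on $\X^n\times\Y^n$ in which the players alternately send one bit, for $\ell$ steps in total. Let $0<\delta<1$, and assume that
\[
K:=3\ell+2\ln(1/\delta)\le r.
\]
Then there is a randomized decision tree $\A$ that makes at most $K/\ln r$ queries and has the following property. For every $z\in\{0,1\}^n$, the output of $\A$ on $z$ is within total variation distance $\delta+200/r$ of the transcript of $\Pi$ on $(x,y)\sim\mu^z$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the pair given by Proposition~\ref{pr:pair}, and let $r=\lfloor\lambda^{-1/11}\rfloor$. Then $r\ge2^{\Omega(\Delta)}$, and $r\ge3600$ if $C$ is large enough. Let $c=\Rcc_{1/3}(f\circ g^n)$. If $c=0$, then $\R_{4/9}(f)=0$. If $12c>r$, then $c\ge2^{\Delta/C}/C$. So we may assume that $1\le c\le r/12$.

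Sample the public coins of an optimal protocol. Insert dummy bits so that the players alternate for exactly $\ell=2c$ steps. Apply Theorem~\ref{thm:sim} with $\delta=1/18$, so that $K\le12c\le r$, and output the answer attached to the simulated transcript. If the simulation aborts, output anything.

Every $(x,y)$ in the support of $\mu^z$ satisfies $g^n(x,y)=z$. Hence the error on each $z$ is at most $1/3+1/18+200/r\le4/9$. The number of queries is at most $12c/\ln r=O(c/\Delta)$. Thus $c=\Omega(\Delta\cdot\R_{4/9}(f))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Put $\theta=r^{-10}$. Note that $\lambda\le\theta$ and $4r\lambda^2\le\theta^2$.

The algorithm maintains distributions $P$ on $\X^n$ and $Q$ on $\Y^n$, the set $J$ of coordinates not yet queried, and a number $\chi$ called the \emph{charge}. We always write $a$ and $b$ for the densities of the marginals of $P$ and $Q$ on $J$. Algorithm~1 describes a step in which Alice speaks. In Bob's steps the two sides are exchanged.

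\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textbf{Algorithm 1:} the randomized decision tree $\A$, on input $z$.

\smallskip
Start with $P=\alpha^n$, $Q=\beta^n$, $J=[n]$ and $\chi=0$. For each of the $\ell$ steps of $\Pi$:
\begin{enumerate}
\item Draw a fresh sample $x\sim P$. Let $\sigma$ be the bit that Alice sends on $x$ at the current node of $\Pi$, and let $\pi$ be its probability under $P$. Condition $P$ on $\sigma$.
\item Form the density-restoring partition of the marginal of $P$ on $J$. Let $(I,\xi,p)$ be the label of the part containing $x_J$. Condition $P$ on this part.
\item Add $\ln(2/(\pi p))$ to $\chi$. If $\chi>K$, abort.
\item Query $z_I$, and let $N=\E b^{I,x}$. If $|N-1|>2r^{-2}$ or $V_\theta(b^{I,x}/N)>r^{-2}$, abort.
\item Replace $Q(y)$ by $Q(y)M_I(x,y)/N$, and replace $J$ by $J\setminus I$. Move to the child $\sigma$ of the current node.
\end{enumerate}
Output the sequence of bits $\sigma$.
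}}
\medskip

Lines 4 and 5 depend on $x$ only through $x_I=\xi$, and on $z$ only through the queried bits $z_I$. In line 5 the new $Q$ is a probability distribution, and its density on $J\setminus I$ is $b^{I,x}/N$.

Fix $z$. A \emph{path} is a sequence of outcomes of lines 1 and 2, each consisting of a bit and a part. A path determines the state of $\A$. It is \emph{complete} if $\A$ performs all $\ell$ steps along it without aborting. We write $w(\gamma)$ for the probability that $\A$ follows the path $\gamma$.

Each outcome is a condition on the speaker's input, so a path $\gamma$ also defines a rectangle $E_\gamma\subseteq\X^n\times\Y^n$. Distinct complete paths define disjoint rectangles, because at their first difference they impose incompatible conditions on the same player. On $E_\gamma$, the transcript of $\Pi$ equals the output of $\A$ along $\gamma$.

The proof rests on three claims. The first bounds the number of queries and records the state between steps.

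\begin{claim}\label{cl:invariant}
$\A$ makes at most $K/\ln r$ queries. At the start, and after each step that does not abort, the density of the next speaker has $V_\theta\le r^{-2}$, and the density of the other player has $V_{2\theta}\le192r^{-6}$.
\end{claim}

The second says that aborting is rare.

\begin{claim}\label{cl:abort}
$\A$ aborts with probability at most $\delta+193/r$.
\end{claim}

The third says that $\A$ does not overestimate the probability of any complete path by much.

\begin{claim}\label{cl:path}
Every complete path $\gamma$ satisfies $\mu^z(E_\gamma)\ge(1-3/r)\,w(\gamma)$.
\end{claim}

Assume the claims for now, and let $\tau$ be any transcript. Summing Claim~\ref{cl:path} over the complete paths with output $\tau$ gives
\[
\Pr_{\mu^z}[\Pi=\tau]\ge(1-3/r)\Pr[\A(z)=\tau].
\]
So the total variation distance is at most $3/r$ plus the probability of aborting. By Claim~\ref{cl:abort}, this is at most $\delta+200/r$. Claim~\ref{cl:invariant} bounds the number of queries. It remains to prove the claims.

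\begin{proof}[Proof of Claim~\ref{cl:invariant}]
We show that, between steps,
\begin{equation}\label{eq:potential}
\ln\|a\|_\infty+\ln\|b\|_\infty+(n-|J|)\ln r\le\chi.
\end{equation}
All three terms on the left are nonnegative, and both sides are initially zero.

Consider a step in which Alice speaks. Line 1 multiplies $\|a\|_\infty$ by at most $1/\pi$. By Fact~\ref{fa:partition}, line 2 then produces an $r$-dense density $a'$ on $\X^{J\setminus I}$ with
\[
\|a'\|_\infty\le\frac{\|a\|_\infty}{\pi p\,r^{|I|}}.
\]
If line 3 does not abort, it follows that the updated charge satisfies
\[
\ln\|a'\|_\infty+\ln\|b\|_\infty+(n-|J|+|I|)\ln r\le\chi-\ln2\le K.
\]
So the total number of queries, including those about to be made in line 4, is at most $K/\ln r$. In particular, $|I|\le r$. We also get $\|a'\|_\infty\le e^K\le e^r$.

Since $M_I\ge0$ and $\E_{y_I}M_I=1$, we have $\|b^{I,x}\|_\infty\le\|b\|_\infty$. If line 4 does not abort, then $N\ge1/2$, and so $\ln\|b\|_\infty$ grows by at most $\ln2$. This restores \eqref{eq:potential}.

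Both weights are zero at the start. After Alice's step the next speaker is Bob, and line 4 guarantees that his density has $V_\theta\le r^{-2}$. Claim~\ref{cl:level} applies to Alice's density $a'$ and gives $V_{2\theta}(a')\le4\theta\cdot48r^4=192r^{-6}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:abort}]
Condition on any history before a step. There are two possible bits, so $\E[\pi^{-1/2}]\le\sqrt2$. Given the bit, $\E[p^{-1/2}]\le2$ by Fact~\ref{fa:partition}. Thus the step multiplies $e^{\chi/2}$ by at most $\sqrt2\cdot\sqrt2\cdot2=4$ in expectation. The final charge therefore satisfies $\E e^{\chi/2}\le4^\ell$, where we freeze $\chi$ upon aborting. The probability that line 3 ever aborts is at most $4^\ell e^{-K/2}\le\delta$.

Now consider line 4 in a step of Alice, again conditioning on the history. The sample drawn in line 1 satisfies $x_J\sim a$, where $a$ is her density at the start of the step. Apply Claim~\ref{cl:listener} with $\eta=r^{-4}$. By Claim~\ref{cl:invariant}, its conclusion fails with probability at most $r^{-2}+192r^{-2}$.

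Suppose that the conclusion holds. It covers every set of size at most $r$. So if line 4 is reached, it covers the set $I$ chosen in line 2, even though $I$ depends on $x$. We obtain
\[
|N-1|\le\sqrt3\,r^{-2}\qquad\text{and}\qquad V_\theta(b^{I,x}/N)\le\frac{3r^{-4}}{N^2}\le12r^{-4}\le r^{-2}.
\]
Hence line 4 does not abort. There are $\ell\le r$ steps, so the total probability of aborting in line 4 is at most $193/r$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:path}]
Let $\gamma$ be a path of $t$ steps that has not aborted. Let $N_1,\ldots,N_t$ be the values computed in line 4, and let $(P,Q,J)$ be the resulting state. We show by induction on $t$ that, for all $(x,y)$,
\begin{equation}\label{eq:exact}
\mu^z(x,y)\,1_{E_\gamma}(x,y)=w(\gamma)\,N_1\cdots N_t\cdot P(x)\,Q(y)\,M_J(x,y).
\end{equation}
For $t=0$ this is the definition of $\mu^z$.

Suppose that Alice speaks next. Let $D\subseteq\X^n$ be the condition given by her bit and part, and let $P'$ and $Q'$ be the updated distributions. Multiply \eqref{eq:exact} by $1_D(x)$. We have $P(x)1_D(x)=P(D)P'(x)$, and $P(D)$ is the conditional probability that $\A$ takes this step. On $D$ we have $x_I=\xi$, and hence
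\[
Q(y)\,M_J(x,y)=N_{t+1}\,Q'(y)\,M_{J\setminus I}(x,y).
\]
This proves \eqref{eq:exact} for the extended path.

Now let $\gamma$ be complete. Summing \eqref{eq:exact} over $(x,y)$ gives
\[
\mu^z(E_\gamma)=w(\gamma)\,N_1\cdots N_\ell\cdot\E[a(x)b(y)M_J(x,y)].
\]
By line 4, $N_1\cdots N_\ell\ge1-2\ell r^{-2}\ge1-2/r$. Since $\lambda\le\theta$, Claim~\ref{cl:invariant} gives $V_\lambda(a)V_\lambda(b)\le192r^{-8}\le r^{-2}$. By Proposition~\ref{pr:mix}, the last factor is therefore at least $1-1/r$. The claim follows.
\end{proof}

Theorem~\ref{thm:sim} is now proved.
\end{proof}

\subsection{Amplifying a Fixed Gadget Using XOR}\label{sec:xor}

We finish by proving Theorem~\ref{thm:xor}. Let $\Delta(g)\ge3$, and take $\alpha,\beta$ attaining it. The sign matrix of $g_t^\oplus$ is $G^{\otimes t}$. By Fact~\ref{fa:spectral} and the multiplicativity of the operator norm,
\[
\disc_{\alpha^t,\beta^t}(g_t^\oplus)\le\|G\|_{\mathrm{op}}^t\le2^{-t(\Delta(g)-2)/4}\le2^{-t\Delta(g)/12}.
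\]
So $\Delta':=\Delta(g_t^\oplus)$ satisfies $\Delta'\ge t\Delta(g)/12\ge t/4$.

Take $C'=8C$, so that $\Delta'\ge2C\log(\R_{4/9}(f)+2)$. Then
\[
2^{\Delta'/C}\ \ge\ 2^{\Delta'/(2C)}\cdot\R_{4/9}(f)\ \ge\ \frac{\Delta'}{2C}\cdot\R_{4/9}(f).
\]
Theorem~\ref{thm:main}, applied to the gadget $g_t^\oplus$, gives a lower bound of $\Omega(\Delta'\cdot\R_{4/9}(f))$. This is $\Omega(t\cdot\Delta(g)\cdot\R_{4/9}(f))$, as required. \qed

\begin{thebibliography}{99}

\bibitem{ABK21} A.~Anshu, S.~Ben-David and S.~Kundu. On query-to-communication lifting for adversary bounds. CCC 2021. arXiv:2012.03415.

\bibitem{AGJ+17} A.~Anshu, D.~Gavinsky, R.~Jain, S.~Kundu, T.~Lee, P.~Mukhopadhyay, M.~Santha and S.~Sanyal. A composition theorem for randomized query complexity. FSTTCS 2017.

\bibitem{BK22} P.~Beame and S.~Koroth. On disperser/lifting properties of the index and inner-product functions. ITCS 2023. arXiv:2211.17211.

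\bibitem{CFKMP} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.}, 2021. arXiv:1904.13056.

\bibitem{FMW25} Y.~Fei, D.~Minzer and S.~Wang. Multi-pass streaming lower bounds for approximating Max-Cut. FOCS 2025.

\bibitem{GSTW23} U.~Girish, M.~Sinha, A.~Tal and K.~Wu. Fourier growth of communication protocols for XOR functions. FOCS 2023. arXiv:2307.13926.

\bibitem{GKMP20} M.~G\"o\"os, S.~Koroth, I.~Mertz and T.~Pitassi. Automating cutting planes is NP-hard. STOC 2020.

\bibitem{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 2016.

\bibitem{GP18} M.~G\"o\"os and T.~Pitassi. Communication lower bounds via critical block sensitivity. \emph{SIAM J. Comput.}, 2018.

\bibitem{GPW17} M.~G\"o\"os, T.~Pitassi and T.~Watson. Query-to-communication lifting for BPP. FOCS 2017. arXiv:1703.07666.

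\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long and D.~Minzer. Hypercontractivity for global functions and sharp thresholds. \emph{J. Amer. Math. Soc.}, 2024.

\bibitem{KLM} N.~Keller, N.~Lifshitz and O.~Marcus. Sharp hypercontractivity for global functions. Preprint, 2023.

\bibitem{LMMPZ22} S.~Lovett, R.~Meka, I.~Mertz, T.~Pitassi and J.~Zhang. Lifting with sunflowers. ITCS 2022.

\bibitem{MM22} Y.~Manor and O.~Meir. Lifting with inner functions of polynomial discrepancy. RANDOM 2022.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{RM99} R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica}, 1999.

\bibitem{She11} A.~A.~Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 2011.

\end{thebibliography}
\end{document}
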